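\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Almost exponential decay of correlations]{Smooth Surface Diffeomorphisms with Almost Exponential Decay of Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given any sequence $a_n=o(n)$, we construct on every compact connected surface an area preserving $C^\infty$ Bernoulli diffeomorphism with nonzero Lyapunov exponents whose correlations decay like $e^{-a_n}$. On the sphere all invariant measures of the map are hyperbolic, area is the only equilibrium measure for the geometric potential, and area lifts to a Young tower with almost exponential tail. On the torus the map is the period map of a smooth incompressible flow. Katok's construction slows a pseudo-Anosov map down at its singularities, which forces polynomial decay. We instead let the singularities wander, and shrink them along their orbits.
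\end{abstract}

\maketitle

\section{Introduction}

For a diffeomorphism $f$ of a compact surface $M$ preserving a smooth probability measure $m$, the \emph{correlations} of two functions are
$$\Cor_n(\varphi,\psi)=\int\varphi\cdot\psi\circ f^n\,dm-\int\varphi\,dm\int\psi\,dm .$$
The \emph{smooth realization problem} asks how fast they can decay on a given surface. We prove (Theorems \ref{sphere} and \ref{all}) that \emph{for every compact connected surface and every sequence $a_n$ with $a_n/n\to0$ there is an area preserving $C^\infty$ Bernoulli diffeomorphism with nonzero Lyapunov exponents such that
\begin{equation}\label{rate}
|\Cor_n(\varphi,\psi)|\le C_\alpha\|\varphi\|_{C^\alpha}\|\psi\|_{C^\alpha}\,e^{-a_n}\qquad\text{for all }\alpha>0,\ n\ge1 .
\end{equation}}
For instance, $a_n=n/\log\log n$ is allowed. We do not reach the exponential rate itself, which remains open for $C^\infty$ maps of the sphere.

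Katok \cite{Kat79} built smooth Bernoulli maps on all surfaces by slowing a toral automorphism down at four points and passing to the sphere. Gerber and Katok \cite{GK82} did the same for pseudo-Anosov maps. Pesin, Senti and Zhang \cite{PSZ16,PSZ19} developed the thermodynamics of the Katok map by means of towers. They obtained exponential decay for the equilibrium measures of $-t\log J^uf$ with $t_0<t<1$, but area corresponds to $t=1$, where there is a phase transition. Pesin, Senti and Shahidi \cite{PSS22} proved polynomial decay for $C^{1+\beta}$ versions of these maps on every surface. Nothing faster can be obtained this way, since a neutral fixed point of a smooth map holds a disk of radius $c/n$ for $n$ iterates. Exponential decay is available for Anosov maps, and through the blow-ups of \cite{KL96} on surfaces of negative Euler characteristic. To our knowledge, no smooth example with faster than polynomial decay has been published on the sphere or the disk.

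The same question arises in fluid mixing \cite{EZ19}. On $\mathbb T^2$, exponentially mixing velocity fields are known that are Lipschitz and time periodic \cite{ELM23}, or smooth and random \cite{BCG23}. Long random periodic protocols mix for a long finite time \cite{DFO26}, and there is a smooth steady example on $\mathbb T^3$ \cite{JZ26}. Theorem \ref{flow} gives a smooth time periodic field on $\mathbb T^2$ with the rate \eqref{rate}.

The obstacle on the sphere is that the invariant foliations must have singularities with one prong. We make them wander. At each iterate the singularity $o$ is carried away together with a three-pronged singularity, and a new one arrives to replace it. We call the departing pair a \emph{dipole}. It travels through an infinite chain of tiny twists placed at points of near tangency. There the expansion before the twist is cancelled by the contraction after it, so a twist that is small in $C^\infty$ has a large effect on the dipole. The chain shrinks the dipole almost exponentially fast, and no point that leaves the chain ever sees a tangency between its stable and unstable directions.

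Several ingredients are borrowed. Orbits of one-pronged singularities occur in the generalized pseudo-Anosov homeomorphisms of de Carvalho and Hall \cite{dCH04}. Realizing prescribed maps by rescaled shears goes back to Turaev \cite{Tur03}; see also \cite{BT19}. Cubic tangencies at the boundary of hyperbolicity were studied in \cite{Enr98}. Our parameter selection is in the spirit of \cite{BC91}, and the splitting of an orbit into short and long pieces follows \cite{BCS22}.

The paper is organized as follows. Section \ref{s:prelim} contains two approximation lemmas. Section \ref{s:model} builds a planar model of the chain, and Section \ref{s:exchange} the exchange of singularities. Section \ref{s:sphere} places both on the sphere. In Section \ref{s:blocks} we cut orbits into hyperbolic blocks, and in Section \ref{s:param} we select a parameter for which weakly expanding blocks are rare. Section \ref{s:ldp} proves a large deviation estimate, and Section \ref{s:tower} deduces the decay of correlations. Sections \ref{s:other} and \ref{s:flow} treat other surfaces and flows.

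\section{Two approximation lemmas}\label{s:prelim}

Until Section \ref{s:other}, maps preserve area and orientation unless we say otherwise. \emph{Homogeneous} means commuting with positive dilations. Directions in the $(x,s)$-plane are named by their slopes $ds/dx$. We write $[a,b]$ for the arc of directions swept counterclockwise from $a$ to $b$; it contains $\infty$ if $b<a$.

\begin{lem}\label{glue}
An exact area preserving embedding of an annulus that is $C^1$ close to the identity can be made equal to the identity near either boundary circle, keeping it unchanged near the other one and $C^1$ close to the identity. Consequently, given a path $A_t$ in $SL(2,\R)$, some diffeomorphism equals $A_0$ near infinity and $A_1$ near $0$ and has derivative everywhere as close to the path as we like. The same holds on $\R^2/\pm1$.
\end{lem}
\begin{proof}
Cut off the generating function. For the second statement do this on many concentric annuli.
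\end{proof}

A \emph{tent} is a map $p\mapsto p+c|X(p)|v$, where $X$ is a unit linear form and $v$ is a unit vector in $\ker X$. Its \emph{size} is $|c|$ and its \emph{direction} is $\ker X$. A composition of tents is piecewise linear, and each factor creates two \emph{kink rays}.

\begin{lem}\label{tents}
Let $H$ be a homogeneous diffeomorphism of $\R^2\setminus0$ and $\epsilon>0$. There is $\iota>0$ such that for every arc $J$ of length $20\iota$ and every $\kappa>0$ there is a composition $V$ of tents with $\|DV-DH\|<\epsilon$. The tents have size at most $\kappa$, total size bounded independently of $\kappa$, and distinct directions outside $J$. The kink rays are distinct and avoid any given finite set of rays.
\end{lem}
\begin{proof}
Homogeneous diffeomorphisms correspond to circle diffeomorphisms, and Hamiltonians $r^2k(\phi)$ to vector fields on the circle. Call $k$ odd if $k(\phi+\pi)=-k(\phi)$. Brackets of odd Fourier modes give all even modes. So by Trotter's formulas $H$ is a $C^1$ limit of finite compositions of flows of odd Hamiltonians.

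The odd Fourier coefficients of $\cos\phi\,|\cos\phi|$ do not vanish. Hence an odd trigonometric polynomial Hamiltonian is an integral of the Hamiltonians $X|X|$ against a bounded density on directions, and $X|X|$ generates tents. Omitting $J$ changes the derivative of the vector field by $O(\iota)$. Use Euler steps of length $1/n$, and in each step a fine Riemann sum. During one step a point changes side for only a proportion $O(1/n)$ of the lines, so the derivatives converge. A small change of the directions gives the last requirements.
\end{proof}

Let $V_\beta$ be obtained by smoothing $|X|$ convexly on $|X|<\beta$ in each factor. Then $V_\beta=V$ outside a $C\beta$-neighborhood of the kink rays. Also $DV_\beta=DV+O(\kappa)$ for $|p|\ge C\beta$, since such a point is near at most one kink.

\section{Collapsing a dipole}\label{s:model}

\subsection{Scales and faults}
A sequence of integers $L_1<L_2<\dots$ is \emph{admissible} if its differences $l_k=L_{k+1}-L_k$ satisfy
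$$\sqrt{L_k}\le l_k\le\vartheta_0L_k,\qquad l_k\le l_{k+1}\le(1+2\vartheta_0)l_k .$$
The small constant $\vartheta_0$ and the large integer $L_1$ are fixed in Section \ref{s:sphere}. Put
$$\ell_0=1,\quad \ell_k=e^{-L_k},\quad\Lambda_k=e^{l_k},\quad\omega_k=\sqrt{\ell_{k+1}\ell_{k+2}},\quad\omega_k'=\omega_k/\Lambda_{k+1},\quad\beta_k=\ell_{k+5}.$$
We drop the index $k$ when it is clear.

Let $\tau$ be smooth and convex, with $\tau(x)=|x+\frac32|-2$ outside $(-2,-1)$. Put $\tau_k(x)=\omega_k\tau(x/\omega_k)$. For $k\ge1$ we bend this function: on $[\ell\Lambda^{10},2\ell\Lambda^{10}]$ its derivative decreases from $1$ to $-1$, with $|\tau_k''|\le C/(\ell\Lambda^{10})$, and it equals $-1$ afterwards. Define
$$\theta_0=-7\omega_0,\qquad\theta_{k+1}=\theta_k+7(\omega_k-\omega_{k+1})/\ell_{k+1}.$$
All $\theta_k$ are tiny. The \emph{fault} $H_k$ preserves $y=s-\tau_k(x)-\theta_kx$ and acts by
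$$x\mapsto x+(\ell_k-\ell_{k+1})\chi(y/\omega_k'),$$
where $\chi$ decreases smoothly from $1$ on $(-\infty,-1]$ to $0$ on $[0,\infty)$. We call $\{-\omega_k'\le y\le0\}$ \emph{strip $k$}; it is a thin V-shaped set. Above the strip $H_k$ is the identity. Below it $H_k$ adds $\tau_k'(x_{\rm after})-\tau_k'(x_{\rm before})$ to slopes. In the strip it turns directions counterclockwise toward the direction of the strip, and never past it.

Let $z=0$ and $w_k=(-\ell_k,(1-\theta_k)\ell_k-7\omega_k)$, so that $w_0=(-1,1)$. Near $z$ and $w_k$ the map $H_k$ is a translation, fixing $z$ and sending $w_k$ to $w_{k+1}$. Strips $k-1$ and $k$ cross on their left arms at $x=-\ell_k/2$. To the right of the crossing, and before the bend, strip $k$ lies above strip $k-1$.

We need a compactly supported version $\hat H_0$ of $H_0$. In the coordinates $(x,y)$, $H_0$ is the time-one map of a Hamiltonian $K(y)$ that vanishes for $y\ge0$. Multiply $K$ by a cutoff $\zeta(x/R,y/R)$, where $R$ is a large constant independent of $L_1$.

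\subsection{A line field}
Put $\cS=[-0.95,-0.4]$. Fix a smooth line field $e$ on $\R^2\setminus\{z,w_0\}$ with the following properties.
\begin{enumerate}
\item[{\bf(F1)}] Near $z$ it is homogeneous. On a ray that meets the graph of $\tau$ at abscissa $x$ it equals $\tau'(x)-1$. Across the sector $s>|x|$ it turns from $0$ through $\infty$ to $-2$, and it is constant near the sides of this sector. It is radial only on the positive $x$-axis.
\item[{\bf(F2)}] Near $w_0$ it is homogeneous about $w_0$. It equals $-2$ on the half-plane $s\ge-x$. Going on clockwise, it stays $-2$ past the radial direction and then increases to $3$. It stays $3$ past the downward vertical and the next radial direction, and then turns through $\infty$ to $-2$. It is radial on exactly three rays.
\item[{\bf(F3)}] We have $e=-2$ near the segment $zw_0$, and $e=0$ near the ray $s=x>0$ and outside a compact set. In the vertical half-strip below the segment, $e\in[-2,3]$, with $e\ge0$ near its sides and for $s\le-10$. Elsewhere $e\in[0,-2]$. Finally $e=3$ in a sector around the negative $s$-axis, for $10\le-s\le10R$.
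\end{enumerate}
Thus $e$ has one prong at $z$ and three at $w_0$. We write $e_z,e_w$ for its homogeneous germs.

\subsection{The chain}
Let $H^z,H^w$ be homogeneous diffeomorphisms; they are specified in Section \ref{s:exchange}. Choose words $V^z,V^w$ for them by Lemma \ref{tents}, with small $\epsilon$, with $J$ centered at the slope $-0.6$, and with $\kappa\ll\iota^2$. We require that all directions be distinct, and that the images of the kink rays avoid the slope $-1$.

Let $U_k$ be the composition of $V^z_{\beta_k}(V^z_{\beta_{k-1}})^{-1}$, centered at $z$, and $V^w_{\beta_k}(V^w_{\beta_{k-1}})^{-1}$, centered at $w_k$. We cut off the profile of the $i$-th tent of each word at $|X|\asymp\ell\Lambda^i$, in the same way for both values of $\beta$. Far from the centers, a point then sees a homogeneous suffix of each word, at most one tent being cut off, and at most one thin strip of an earlier tent. So it is near a bounded number of kinks. Therefore $DU_k=I+O(\kappa)$ outside $C\beta_{k-1}$-neighborhoods of $z$ and $w_k$.

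\emph{Stage} $k\ge1$ of the chain is a list of $P$ \emph{sites}. Site $j$ has a direction $d_j=\ker X_j$ and acts by a shear $p\mapsto p+\phi_j(X_j(p))v_j$ with $v_j\in d_j$. The directions of one stage are, in order,
\begin{gather*}
A_1=-0.9,\ \ A_2=-0.8,\ \ -0.78,\ \ \mathcal I,\ \ B_1=-0.6+\iota,\ \ B_2=-0.6,\\
E_1=-0.75+\Lambda^{-4},\ \ 10,\ \ \infty,\ \ -10,\ \ -5,\ \ \theta_k,\ \ \infty,\ \ 10,\ \ 5,\ \ E_2=-0.75 .
\end{gather*}
The sites $\infty,\theta_k,\infty$ carry the three shears whose product is $H_k$, namely $s\mapsto s-\tau_k(x)$, the slip along $\theta_k$, and $s\mapsto s+\tau_k(x)$.

The list $\mathcal I$ carries the tents of $U_k$, separated by groups of auxiliary sites:
$$\mathcal I=\mathcal G^-,\ \text{tent},\ \mathcal G^+,\ \text{tent},\ \mathcal G^-,\ \dots,\ \mathcal G^+ .$$
Here $\mathcal G^-$ consists of three increasing slopes in $(B_2-3\iota,B_2-2\iota)$, and $\mathcal G^+$ of three decreasing slopes in $(B_1+2\iota,B_1+3\iota)$. We add a tent of size zero if necessary. The pairs $A=(A_1,A_2)$ and $B=(B_1,B_2)$ are called \emph{walls}.

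Put $d_0=0$. Normalize the forms by $X_0=s$, $X_1=x+s/0.9$ and $X_{j+1}\wedge X_j=\sigma_j\,dx\wedge ds$, where $\sigma_j=\pm1$ and $\sigma_0=1$. Then
$$X_{j+1}+\sigma_j\sigma_{j-1}X_{j-1}=\alpha_jX_j .$$
The sign of $\sigma_j\alpha_j$ depends only on the cyclic order of $d_{j-1},d_j,d_{j+1}$. We choose $\sigma_j$ so that $\alpha_j>0$. By adding a site to the first group and adjusting its gaps, we arrange that $P$ is even and that the forms are $P$-periodic up to sign. This holds up to tiny summable errors caused by $\theta_k$ and $\Lambda_k^{-4}$. With $X_{j+1}(v_j)=1$, the values $X_j$ along an orbit satisfy
\begin{equation}\label{rec}
X_{j+1}+\sigma_j\sigma_{j-1}X_{j-1}=\Phi_j(X_j),\qquad\Phi_j(X)=\alpha_jX+\phi_j(X).
\end{equation}
A shear with $\phi_j'\ge0$ turns $d_{j-1}$ toward $d_j$ along the arc that avoids $d_{j+1}$. We call this the \emph{sense} of the site. It is counterclockwise at $A_1,A_2$ and from the first site $10$ to the site $\theta_k$. It is clockwise at $B_1,B_2,E_1$ and from the second site $\infty$ to $E_2$. In particular the slip of $H_k$ has the sense of its site.

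To each $\phi_j$ we add a \emph{barrier}. It vanishes for $|X|\le W_j$. Its derivative increases from $0$ to $M=\Lambda^{C_2}$ on an interval of length $\ell\Lambda^{-10}/M$, and is at least $M$ beyond that interval. For a given orbit the site is \emph{closed} if $|X_j|$ lies beyond the interval, \emph{active} if it lies in it, and \emph{open} if it is not closed. The widths $W_j$ are:
\begin{itemize}
\item $C_B\ell$ on wall $B$ and $C_A\ell$ on wall $A$, with constants $1\ll C_B\ll C_A$;
\item from $-0.78$ to the end of $\mathcal I$, $\ell$ times increasing powers of $\Lambda$, beyond all cutoffs of the tents;
\item $\ell\Lambda$ at $E_1$ and $E_2$;
\item $\ell\Lambda^{11},\dots,\ell\Lambda^{17}$ at the sites $10,\infty,-10,-5,\infty,10,5$, and $\ell\Lambda^{18}$ at $\theta_k$.
\end{itemize}
A \emph{run} is a maximal string of open sites. It is \emph{long} if it has at least three sites, and \emph{main} if it starts at site $1$.

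\subsection{Runs are nondegenerate}

\begin{lem}\label{short}
There is $c>0$ such that $\Phi_j'\ge c$, and $\Phi_j'\Phi_{j'}'-\sigma_j\sigma_{j'}\ge c$ whenever $j'\equiv j+1\pmod P$.
\end{lem}
\begin{proof}
Barriers and the slip only increase $\Phi_j'$. A tent has size at most $\kappa\ll\iota^2$, and its two neighbors are at angle at least $c\iota$ from each other. The shears $\pm\tau_k$ change slopes by at most $1$, while the slopes of their neighbors differ by about $20$ and $10$. This gives the first inequality.

The second needs proof only for two sites of the same sense. It then says that the arc from $d_{j-1}$ through $d_j$ to $d_{j+1}$ stays away from $d_{j+2}$. This is read off from the list, with a margin that covers the tents and $\pm\tau_k$.
\end{proof}

\begin{lem}\label{side}
Let the sites $i,\dots,j$ form a long run with $i>1$. There is $C_1$, independent of $C_2$, with the following property. Every unit vector within $\Lambda^{-C_1}$ of $d_{i-1}$ is mapped by the run to a vector of length at least $\Lambda^{-C_1}$, at angle at least $\Lambda^{-C_1}$ from $d_{j+1}$.
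\end{lem}
\begin{proof}
Two consecutive open sites bound the norm of the point by a constant times the larger width. So do the two neighbors of the site $\theta_k$. Within one stage of a run, the norm changes by a bounded factor and a term $O(\ell)$.

It follows that a run containing a whole wall extends back to site $1$. So our run contains no wall. It ends at the next wall or at $E_2$. Its only possibly active sites are the first two (not counting $\theta_k$), the site $E_2$, and the first site of the next wall. The site $\theta_k$ is neither active nor one of the two bounding closed sites.

\emph{Runs before wall $B$.} Regard the complement of $[B_2,B_1]$ as a line. On it, each $d_{n+1}$ lies outside the interval spanned by $d_{n-1}$ and $d_n$. So the first two barriers move the direction within this line, and it stays at distance $c\iota$ from the ends. The tents change it by $O(\kappa)$. Indeed, if the run starts near wall $A$ they compose to $U_k$. Otherwise the point is beyond all cutoffs and meets a bounded number of them. A barrier at $B_1$ moves the direction toward $B_1$ without crossing $B_2$.

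\emph{Runs after wall $B$.} The norm is at least $cC_B\ell$, so the point is away from the tip of the strip. Put $\eta=\Lambda^{-4}$. We claim that the direction reaches the site $E_2$ inside $[E_2+\eta/2,\,-1+\theta_k]$, except in the bend, which is treated separately.

Before the first site $\infty$ the direction lies in $[E_1,\infty]$. Off the strip, $H_k$ adds a number between $-C\Lambda^{-10}$ and $2$ to the slope. Barriers at $-10$ and $-5$ push it no further than $-4$. On the strip, where $\tau_k'=-1$, the slip pushes it no further than $-1+\theta_k$. In a run that starts later, barriers at the sites $\infty,10,5$ turn it clockwise from $[-11,-1+\theta_k]$, no further than $5$.

On the rest of the strip the norm is at most $C\ell\Lambda^{10}$, so no site between $E_1$ and $E_2$ is active. Where $\tau_k'=1$, the direction starts in $[E_1,B_1]$ and is pushed no further than $1+\theta_k$.

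In the bend both $E_1$ and $E_2$ are closed. Let $a$ be the slope $dy/dx$ of $E_1$ before the slip, and $b$ that of $E_2$ after it. Then $a-b=\eta+O(\Lambda^{-10})$. The slip sends $(1,a)$ to $(1-\epsilon a,a)$ with $0\le\epsilon\le\Lambda^3$. Its determinant with $(1,b)$ has absolute value
$$a-b+\epsilon ab\ \ge\ (a-b)\bigl(1-\tfrac14\epsilon(a-b)\bigr)\ \ge\ \eta/2 .$$
This settles the bend and proves the claim.

Barriers at $E_2$ and $A_1$ do not move a direction into $(A_1,E_2)$, and the closed site is the one that follows them. Finally, a barrier preserves the component $X_n$ of the vector, and the direction arriving at an active site is at angle at least $\Lambda^{-C}$ from $d_n$. So lengths and errors change by factors $\Lambda^{\pm C}$ that do not depend on $M$.
\end{proof}

For main runs we precede site $1$ by $\hat H_0$. Near $z$ and $w_0$ we precede $\hat H_0$ by $V^z_{\beta_0}$ and $V^w_{\beta_0}$. Call an initial vector \emph{good} if it is within a small angle $\epsilon_0$ of $e$. Near $z$ and $w_0$ we require this of its image under $DH^z$ or $DH^w$.

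\begin{lem}\label{main}
There is $c>0$ with the following properties. Let $\xi$ be a good unit vector. If $\hat H_0$ takes its base point outside the ball of radius $cC_B\ell_1$ about $z$, then the image of $\xi$ has length at least $c$ and direction outside $\cS$. If the point starts a main run that ends at a closed site $j+1$, then the image of $\xi$ has length at least $c$ and angle at least $c$ from $d_{j+1}$.
\end{lem}
\begin{proof}
In a long main run only walls can be active. We first ignore their barriers. All slopes below are understood up to an error of angle $1/100$, except where they are compared with $\theta_k$.

\emph{Step 1: three types of points.} Suppose a point passes wall $A$ of stage $k+1$. Then it entered $H_k$ in one of three ways:
\begin{itemize}
\item[(Z)] above strip $k$, within $C\ell_{k+1}$ of $z$;
\item[(W)] below strip $k$, within $C\ell_{k+1}$ of $w_k$;
\item[(S)] inside strip $k$.
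\end{itemize}
Since $\ell_{k+1}\ll\omega_{k-1}$, in the first two cases all earlier faults acted on the point as translations. The maps $U_i$ then telescope to $V_{\beta_k}$. So, unless the point is still within $C\beta_k$ of the center, it enters $H_k$ with direction $e_z$ or $e_w$. We will show that
\begin{equation}\label{strip}
\text{on entering $H_k$ in strip $k$, the slope minus $\tau_k'(x)$ lies in }[-1.1,\ \theta_k).
\end{equation}
The slip preserves this interval. So a point enters $H_{k+1}$ with slope $e_z$, or $e_w+1+\tau_k'(x)$, or $v+\tau_k'(x)$ with $v\in[-1.1,\theta_k]$, according to its type.

For $k=0$, \eqref{strip} holds by (F1)--(F3) at all points that pass the next wall. Now consider a point in strip $k+1$. For type Z, (F1) gives the value $-1$. A point of type W lies on the left arm, above $w_{k+1}$, where $e_w=-2$ and both $\tau'$ equal $-1$. A point of type S lies at the crossing of the two strips. There $U_{k+1}$ is the identity, both $\tau'$ equal $-1$, and $v\le\theta_k\le\theta_{k+1}-\Lambda^{-1}$. This proves \eqref{strip}.

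\emph{Step 2: leaving.} Suppose $H_k$, $k\ge1$, takes the point to distance at least $cC_B\ell_{k+1}$ from $z$. We claim that its direction then lies in $[0,-1+\theta_k]$, and hence outside $\cS$. Types now refer to $H_{k-1}$.

In strip $k$ the claim follows from \eqref{strip}. Above strip $k$, a point of type Z is essentially in the sector $s\ge|x|$, where $e_z\in[0,-2]$. Points of types W and S are on the left arm and have slope in $[-2.1,-1+\theta_k]$.

Below strip $k$, points of types Z and S have $x\ge-0.6\,\ell_k$, so they end to the right of the tip. Their final slopes are
$$e_z+1-\tau_k'(x)\qquad\text{and}\qquad v+1+\tau_{k-1}'(x)-\tau_k'(x).$$
The first is nonnegative, because the radial projection of the point to the tip of the strip has larger $\tau_k'$. The second is at least $-0.1$, and in fact nonnegative up to our error, because $\tau'_{k-1}\ge\tau_k'$ and $v\ge-1$ up to that error.

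For type W below strip $k$, let $x'$ be the abscissa relative to $w_k$. The two faults $H_{k-1}$ and $H_k$ add a number in $[0,4]$ to $e_w$. If $x'\ge2\ell_{k+1}$, this number is at least $2$, and $e_w\in[-2,3]$. If $|x'|\le2\ell_{k+1}$, the point is near the downward vertical and $e_w=3$. If $x'\le-2\ell_{k+1}$, nothing is added and $e_w\in[3,-2]$. The claim follows.

For $H_0$ the same cases follow from (F1)--(F3). It remains to consider the cutoff in $\hat H_0$. Off the strip, the cut off flow is $O(1/R)$-close to the identity in $C^1$, in the coordinates $(x,y)$. So slopes change by more than $O(1/R)$ only near the negative $s$-axis. There they change by at most $2$, and $e=3$. In the strip, $v=dy/dx$ satisfies
$$\dot v=av^2+O(R^{-1})v+O(\omega_0'R^{-2}),\qquad 0\le a\le C/\omega_0' .$$
Thus $v$ cannot pass beyond $O(\omega_0'R^{-2})$, and the conclusion is the same.

\emph{Step 3: barriers.} An active barrier moves the point by a negligible amount, and occurs only at points to which Step 2 applies.

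On wall $A$, barriers turn the direction counterclockwise, no further than $A_2$. The run then ends on wall $A$ or on wall $B$, since $C_B\ll C_A$. On wall $B$, barriers turn the direction clockwise, no further than $B_2$. In both cases the direction avoids the closed site, if that site is on one of these two walls.

Suppose the run passes an active wall $B$. The next fault turns the direction counterclockwise toward $1+\theta$, $-1+\theta$ or $\infty$, on the right arm, the left arm, or the vertical half-strip respectively. By Steps 1 and 2 the direction lies between $B_2$ and that limit. So it stays away from $[A_1,A_2]$, and the run ends on the next wall $A$.

Lengths decrease by at most a bounded factor in a bounded number of stages. In all other stages the map is a translation, a telescoping word, or a slip at the crossing of two strips. Such a slip increases the $x$-component of the vector.
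\end{proof}

\begin{rmk}\label{robust}\rm
We use three further consequences of these proofs. We enlarge $C_1$ as needed, still independently of $C_2$.

(a) Let $k_0$ be the first stage at which a point of a main run is farther than $\omega_{k_0}/10$ from $z$ and $w_{k_0}$. Let $K$ be its last stage. In the stages strictly between $k_0+1$ and $K-1$ the point is at the crossing of two strips.

(b) The lemmas survive errors of size $\Lambda^{-C_1}$ in the derivative of each site, and of size $\ell\Lambda^{-C_1}$ in its values. Near $z$ or $w_k$, conjugating by $V_{\beta_k}$ turns the errors into summable $C^1$ perturbations of the identity. So there are unique initial points $z^*,w^*$, very close to $z,w_0$, that follow the centers forever. Positions relative to them are distorted by a factor close to $1$.

(c) Consider two orbits of the same run. Suppose that their values $X_j$ agree to within $\ell\Lambda^{-C_1}$ at every site. For a main run, require this only within five stages of $k_0$ or $K$. Then the difference of the two orbits obeys the same estimates as a tangent vector. Indeed, it satisfies the linearization of \eqref{rec} with mean values of $\Phi_j'$. For barriers, and for slips at a crossing, we used only the sign of the slope.
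\end{rmk}

\section{Exchanging a singularity}\label{s:exchange}

We use the flat coordinates $(u,v)=(X_1,X_0)$ in the model plane. The slope $0$ is then horizontal, and the vertical lies in the interior of $\cS$. Put $D_\lambda(u,v)=(\lambda u,v/\lambda)$ and $\mathcal R(u,v)=(v,u)$. Let $\mathcal C=\R^2/\pm1$, with vertex $o$.

Take the half-plane $u\ge0$ and fold the boundary segment $|v|\le b$ at its midpoint $z$. Glue the two remaining boundary rays to the boundary of the half-plane $u\le0$. The result $Y(\infty,b)$ has angle $\pi$ at $z$ and angle $3\pi$ at one other point $w$. If we replace the left half-plane by a strip of width $a$ whose left side is folded at a point $o$, we get a surface $Y(a,b)$. Cutting it along the horizontal leaves through $w$ shows that
\begin{equation}\label{swap}
\mathcal RY(b,a)\cong Y(a,b),\quad\text{with $o$ and $z$ interchanged.}
\end{equation}
Also $D_\lambda Y(a,b)=Y(\lambda a,b/\lambda)$.

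\begin{lem}\label{chart}
There is an area preserving homeomorphism $\Psi\colon Y(\infty,1)\to\R^2$ taking $z,w$ to $z,w_0$, with the following properties. It is a diffeomorphism off these points and homogeneous near them. It takes the horizontal direction as close to $e$ as we like. It is a translation far to the left. At infinity it has bounded displacement and $D\Psi\to I$.
\end{lem}
\begin{proof}
\emph{Germs.} In each sector between radial rays, take a leaf $\gamma$ of $e_z$ or $e_w$, parametrized by swept area. Then $(u,v)\mapsto v\gamma(u/v)$ is homogeneous and area preserving. It is linear near the prongs, since $e$ is constant there. By moving the straight ends of $\gamma$ slowly, far out, we make adjacent linear maps agree. This changes directions very little.

\emph{Extension.} The segment $zw_0$, its continuation beyond $w_0$, and the downward ray from $w_0$ are transverse to $e$. They cut the plane into two half-planes without singularities, outside a compact part of which $e$ is horizontal. By the Poincar\'e--Bendixson theorem and the index formula, each half-plane is swept out by the leaves issuing from its boundary. This is the pattern of the horizontal foliation of $Y(\infty,1)$. So the germs extend to a diffeomorphism $\Psi_0$, not yet area preserving, that takes horizontal leaves close to leaves of $e$. We can take it to be a translation for $|v|$ large.

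Changing the spacing of the leaves slowly, we make $\Psi_0$ a translation far to the left. Far to the right we make it the time-one map of a homogeneous Hamiltonian of degree one. This map absorbs the vertical shifts $\pm1$ in the gluing.

\emph{Area.} The Jacobian of $\Psi_0$ equals $1$ near $z,w$ and outside a compact set. Integrating along half-leaves, write the defect of the area form as $d(b\,dv)$, with $b=0$ near $z$ and $w$. Far to the left and right, $b\,dv=m_\mp(v)\,dv$ with $m_\mp$ compactly supported. Subtract a closed form carried by leaves that cross from left to right, so that $\int m_-=0$.

Far to the left, cut off a primitive of $m_-$ slowly. Far to the right, deform a primitive of $m_+$ slowly into a homogeneous function of degree zero that is locally constant outside a sector. Apply Moser's argument \cite{Mos65} with the resulting one-form. Its flow is tangent to the horizontal leaves, except far away. There it is Hamiltonian, with arbitrarily small second derivatives in $uu$ and $uv$. So it moves the horizontal direction arbitrarily little.
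\end{proof}

For large $\lambda_1$, the map $\Psi$ induces $h_2\colon Y(\lambda_1,1)\to\mathcal C$. It is an isometry near $o$, and its bi-Lipschitz constant does not depend on $\lambda_1$. It places a copy of the model plane, the \emph{outgoing dipole}, on the horizontal prong of $o$. The map $h_1=\mathcal Rh_2^{-1}\mathcal R$ has a reflected copy, the \emph{incoming dipole}, on the vertical prong. Using \eqref{swap}, define
$$h=h_2\circ D_{\lambda_1}\circ h_1\colon\ \mathcal C\to Y(1,\lambda_1)\to Y(\lambda_1,1)\to\mathcal C .$$
It sends the incoming $z$ to $o$, the point $o$ to the outgoing $z$, and the incoming $w$ to the outgoing $w$. It is homogeneous near these three points and smooth elsewhere. Extend $e$ horizontally to $\mathcal C$. For $\lambda_1$ large we have:
\begin{enumerate}
\item[{\bf(H)}] every vector at angle at least $\epsilon_0/2$ from $\mathcal Re$ is expanded by $Dh$ and mapped to within $\epsilon_0/2$ of $e$.
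\end{enumerate}

Give $o$ the smooth structure for which the first of the three germs is smooth. The other two germs are the maps $H^z$ and $H^w$ of Section \ref{s:model}. By Lemma \ref{glue}, we may replace them near their centers by $V^z_{\beta_0}$ and $V^w_{\beta_0}$. Composing with $\hat H_0$ at the outgoing dipole and with $\mathcal R\hat H_0^{-1}\mathcal R$ at the incoming one, we get a smooth diffeomorphism $\hat h$ of $\mathcal C$.

At infinity $Dh\to D_{\lambda_1}$. So for any $\lambda\ge\lambda_1$, Lemma \ref{glue} lets us make $\hat h$ equal to $D_\lambda$ outside a disk, with derivative close to the matrices $D_{\lambda'}$, $\lambda_1\le\lambda'\le\lambda$, in between. We use the freedom in this gluing to arrange two things. The forward orbit of the outgoing $z$ leaves the disk on the horizontal prong, and the derivative along it is a power of $D_\lambda$. We do the same for the backward orbit of the incoming $z$. The disk does not depend on the admissible sequence, and we may rescale it at will.

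\section{The diffeomorphism of the sphere}\label{s:sphere}

\subsection{The skeleton}
Let $S^2=\mathbb T^2/\pm1$, with its flat area $m$. Let $g$ be induced by a high power of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ that fixes the four cone points. In eigencoordinates $g=D_\lambda$. Each cone point gets an outgoing chain and an incoming chain, on disjoint sets of saddles. We describe an outgoing chain. An incoming chain is the same construction for $g^{-1}$, with $u$ and $v$ interchanged and with tents of size zero.

Choose periodic points $p_i,q_i$, $i\in\mathbb Z/P$. Choose heteroclinic points on the torus,
$$c_i=p_i+(u_i,0)=q_{i+1}+(0,v_i),\qquad c_i'=q_i+(u_i',0)=p_i+(0,v_i'),$$
called \emph{roots} and \emph{centers}. Since separatrices are dense, for some large $I$ we can have
$$u_i,\ \sigma_{i+1}v_i\in[I,1.04I],\qquad u_i'>0,\qquad\sigma_{i+1}v_i'>0 .$$
Choose also a point $c_*=q_1+(0,v_*)$ on the horizontal prong of $o$, with $\sigma_1v_*\in[1.05I,1.1I]$. Take $\lambda$ so large that all $p_i,q_i$ are fixed. Let $\Gamma$ be the union of all these orbits, the cone points, and any given finite set of further fixed points.

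The remaining constants are chosen in the following order, each one extreme compared with the previous ones:
$$C_2,\quad\vartheta_0,\quad\lambda,\quad\delta,\quad\text{the size of the exchange disks},\quad\delta_0,\quad\rho_0,\quad\rho,\quad L_1 .$$
We choose $\delta$ so that no point of $\Gamma$ has distance in $[\delta/100,100\delta]$ from a saddle. We insert the rescaled map $\hat h$ at each cone point, with a scale for which the orbit of $z$ passes through $c_*$. The constant scale factor of the model plane is suppressed below.

\subsection{Near tangencies}
Let $\Theta$ be the even function with $\Theta(0)=0$ and $\Theta'(\xi)=e^{-1/\xi^2}$ for $\xi>0$. For $\sigma=\pm1$, a generating function $G(\xi,\eta)$ defines a map $(\xi,\eta^-)\mapsto(\eta^+,\xi^+)$ by
\begin{equation}\label{gen}
\eta^++\sigma\eta^-=G_\xi(\xi,\eta^+),\qquad\sigma\xi^+=\xi-G_\eta(\xi,\eta^+).
\end{equation}
For $G=0$ this is a quarter turn. In general $\partial\eta^+/\partial\xi=G_{\xi\xi}/(1-G_{\xi\eta})$.

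There is a diffeomorphism supported in the unit disk that is given near $0$ by $G=\frac12\xi^2\eta^2+\Theta(\xi)$ and has $\partial\eta^+/\partial\xi>0$ away from $0$. To build it, interpolate $G_{\xi\xi}$ to a small positive constant on a small annulus, and then use Lemma \ref{glue} along a path of matrices with positive first entry. Rescale it to radius $\rho$, and apply it at each center $c_i'$, with $\sigma=\sigma_i$, before applying $g$. We keep the letter $\Theta$ for the rescaled function. An orbit's visit to one of these disks is a \emph{pass}. At every pass
\begin{equation}\label{strong}
\partial\eta^+/\partial\xi\ \ge\ c\rho^{-2}\bigl(|\eta^+|^2+|\eta^-|^2\bigr).
\end{equation}

\subsection{Plateaus}
Put $C_3=3C_1$. For the $r$-th site $j$ of stage $k$, let $\mu_j=\lambda^{-n_j}$ be the power of $\lambda$ closest to $\ell_k\Lambda_k^{C_3-r/2P}$. Then $n_{j+1}-n_j$ is large.

The \emph{designated orbit} makes its $j$-th pass at the center $c_j'$, with $\xi=\xi_j$. It then takes $n_j$ steps to the root $c_j$, and $n_{j+1}$ more steps to the next center. Its offsets at this pass are $\eta_j\approx u_j\mu_j$ and $\eta^-_j\approx v_{j-1}\mu_j$. We determine $\xi_j$ by $\Theta'(\xi_j)=h_j$, where
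$$h_j=(u_j+\sigma_jv_{j-1})\mu_j .$$
For $j=1$ we count $n_1$ from the point $z$, use the offset that this produces, and let $z$ play the role of the previous root.

Let $I_j$ be an interval about $\xi_j$ of length $cn_j^{-3/2}$. These intervals are disjoint, and $\Theta''\asymp n_j^{3/2}\mu_j$ on $I_j$. Replace $G$ there by
$$G=\tfrac1{2\rho^2}\,\xi^2\bigl(\eta^2+\chi_j(\xi)(\eta_j^2-2\eta_j\eta)\bigr)+\Theta_j(\xi).$$
Here $\chi_j$ is a cutoff equal to $1$ on the middle half of $I_j$. Put $X=\mu_j(\xi-\xi_j)$ and $J_j=\{|X|\le\ell\Lambda^{C_1}\}$. On $J_j$ we require
$$\Theta_j'(\xi)=\eta_j+\sigma_j\eta_j^-+\mu_j\Phi_j(X),$$
with the barrier rising to the size of $\Theta''/\mu_j^2$ within $J_j$. Off $J_j$ we take $\Theta_j''\asymp\Theta''$, and $\Theta_j=\Theta$ near the ends of $I_j$. This is possible because $|J_j|\le\Lambda^{-C_1}$ is much smaller than $|I_j|$. The part of $J_j$ where the site is open is the \emph{plateau} $j$. The rest of $J_j$ forms its \emph{shoulders}.

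The change in $G$ has $C^r$ norm at most $\mu_j\Lambda^{Cr}$. So the resulting map is always $C^3$, uniformly in the admissible sequence, and
\begin{equation}\label{smooth}
\text{it is $C^\infty$ if } l_k/L_k\to0 .
\end{equation}
The error caused by $\chi_j$ in $G_{\xi\xi}$ is at most $\frac12\rho^{-2}\eta^2+Cn_j^6\mu_j^2$. So \eqref{strong} still holds off $J_j$. On $J_j$ we have
$$G_{\xi\xi}=\rho^{-2}(\eta^+-\eta_j)^2+\mu_j^2\,\Phi_j'(X).$$

At the root after pass $j$, the flat coordinates of a nearby orbit, relative to the designated one, are $(X_{j+1},\sigma_jX_j)$. So \eqref{gen} becomes the recurrence \eqref{rec}. The relative errors are $O(\mu_j)$, which Remark \ref{robust}(b) allows.

Finally we compose with local translations, tiny in $C^1$. They put the origin of the model on the designated orbit. They also make the incoming points $z^*,w^*$ go exactly to the centers of $V^z_{\beta_0}$ and $V^w_{\beta_0}$ determined by the outgoing points $z^*,w^*$, the first of them by way of $o$. Call the resulting diffeomorphism $f_0$.

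We will use the family $f_t$ obtained by composing $f_0$ with the time-$t_i$ maps of finitely many Hamiltonian vector fields $Z_i$, specified in Section \ref{s:param}. These fields vanish within distance $\delta$ of $\Gamma$, and $t$ ranges over a tiny cube. We write $f=f_t$.

\section{Hyperbolic blocks}\label{s:blocks}

A pass is \emph{weak} if $\xi$ lies on some plateau $j$ and $|\eta^+-\eta_j|\le\delta_0\mu_j$. Every other pass satisfies \eqref{strong}, with $c$ replaced by a constant that does not depend on $\rho$. Two weak passes are \emph{linked} if the root after the first is the root before the second.

\begin{lem}\label{linked}
Three successively linked weak passes lie on plateaus $j-1,j,j+1$. So a maximal string of at least three linked weak passes is a long run of the model. The passes that bound it, other than the start of a main run, lie on the shoulders of the neighboring plateaus.
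\end{lem}
\begin{proof}
At the middle pass, $X_{j+1}\pm X_{j-1}=O(\ell\Lambda^{C_1})$. If the next pass is on a plateau $j'\ne j+1$, then $|X_{j+1}|\asymp\max(\mu_{j'},\mu_{j+1})\gg\ell\Lambda^{C_1}$. The same holds on the other side. The two maxima have indices in different classes modulo $P$, so they cannot cancel. For the last statement, the value of $X$ at a bounding site is at most $\ell\Lambda^{C_1}$ along a long run.
\end{proof}

We cut each orbit into \emph{blocks}.
\begin{enumerate}
\item[{\bf(B1)}] A pass that is not weak, together with $n$ steps on each side. The \emph{depth} $n$ is the largest integer with $\lambda^n|\eta^\pm|\le\rho_0$ for both signs. If the pass is on a shoulder and $|\eta^+-\eta_j|\le\delta_0\mu_j$, we reduce $n$ by $\frac14\log_\lambda M$.
\item[{\bf(B2)}] A maximal string of linked weak passes, from root to root. It is extended by one step on each side if it has at most two passes, and by $\frac1{10}\log_\lambda M$ steps otherwise. The depth of a weak pass is $n_j$.
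\item[{\bf(B3)}] An \emph{exchange}: a step that starts in the incoming ball or ends in the outgoing ball. These are fixed balls about the dipoles, outside which $\hat H_0=\mathrm{Id}$ and $D\Psi$ is close to $I$. We extend the step by one step on the inner side, and on the outer side until the orbit has left the exchange disk. We merge it with an overlapping exchange, and with the string of weak passes that begins at plateau $1$, if there is one.
\item[{\bf(B4)}] A \emph{stay}: a maximal string of remaining steps within $\delta$ of one saddle.
\item[{\bf(B5)}] Any other single step.
\end{enumerate}
Apart from the mergers in (B3), these time intervals are disjoint. Blocks of the first four kinds lie within $\delta$ of $\Gamma$, so they do not depend on $t$. An orbit with an infinite block is a saddle or is not recurrent.

Each block gets a \emph{label}, which records its kind, place and length, and the following data.
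\begin{itemize}
\item For (B1), a rectangle in $(\xi,\eta^+)$ on which the above lower bound for $G_{\xi\xi}$ is constant up to a bounded factor. For this we cut dyadically in $\eta^+$ and $\Theta''$, and at the ends of the plateaus and the $J_j$. We do not cut where a term is negligible.
\item For long runs, the data of Remark \ref{robust}(c).
\item For a short string of weak passes, their plateaus.
\item For (B3) and (B5), a cell of a fine finite cover.
\end{itemize}
We let all thresholds overlap slightly. Then a label of length at most $T$ stays valid for all orbit pieces within some distance $\epsilon(T)$ of one that satisfies the exact thresholds. An \emph{itinerary} is a sequence of valid labels.

\begin{prop}\label{blocks}
Each label has a \emph{gain} $\gamma\ge2$ with the following property. Take two orbit pieces with this label. Their differences at the two ends are related, in flat coordinates, by a matrix $(m_{ij})$ with
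$$|\det|\le2,\qquad|m_{11}|\ge2e^{\gamma},\qquad|m_{12}|,\,|m_{21}|\le|m_{11}|/10 .$$
The sign of $m_{11}$ depends only on the label. The same holds for the derivative. The number of labels of length $n$ and gain at most $\gamma$ is at most $Cn^Ce^{\gamma/3}$.
\end{prop}
\begin{proof}
The kinds (B4) and (B5) are clear, using (H) in the exchange disks.

For (B1), apply the mean value theorem to \eqref{gen}. We get $m_{11}\asymp\lambda^{2n}G_{\xi\xi}$, with $G_{\xi\xi}$ averaged over a segment in the rectangle, while $m_{12}$ and $m_{21}$ are bounded. By \eqref{strong}, $|m_{11}|$ is large because $\rho\ll\rho_0$. On a shoulder with reduced depth, $|m_{11}|\ge cM^{1/2}$.

For one or two weak passes, Lemma \ref{short} bounds $1/|m_{11}|$, $|m_{12}/m_{11}|$ and $|m_{21}/m_{11}|$ between the roots by a constant independent of $\lambda$. The two extra steps absorb it. For a long run that is not main, Lemma \ref{side} bounds these numbers by $\Lambda^{C}$. The extension absorbs this and leaves a gain of at least $\frac1{10}\log M$.

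For (B3), take a vector that is nearly horizontal at the start of the incoming run, or just before the incoming ball. Apply Lemma \ref{main} backward in time to the vectors near $\mathcal Re$. Since area is preserved, our vector arrives at angle at least $\epsilon_0/2$ from $\mathcal Re$, with length at least $c$. By (H) it becomes good. Lemma \ref{main} then shows that it leaves with length at least $c$, at a definite angle from the vertical. The extensions finish the estimate as before. Remark \ref{robust}(c) gives the statement for differences.

A long run has at most $\Lambda^{C}$ labels, where $C$ does not depend on $C_2$. So the count follows once $C_2$ is large. The other kinds have polynomially many labels.
\end{proof}

In particular the cone $|\delta v|\le\frac18|\delta u|$ is invariant at the ends of blocks, and each block expands it by at least $e^\gamma$. Hence \emph{every invariant measure of $f$ is hyperbolic}.

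Some long blocks have small gain, and we now locate them. Put
$$\vartheta(n)=\min\{l_k/L_k:\ L_k\le n\}.$$
Fix $\vartheta_*>0$, and consider only blocks that involve stages with $l_k/L_k\ge\vartheta_*$. From now on, small constants $c$ may depend on $\vartheta_*$ but not otherwise on the admissible sequence.

A pass of depth $n$ is \emph{resonant} if
\begin{equation}\label{res}
|\eta^++\sigma\eta^--h|\le\lambda^{-n}e^{-c_0n}\qquad\text{for some }h\in\{0,h_1,h_2,\dots\}.
\end{equation}
For $c_0=c_0(\vartheta_*)$ small, every deep pass with $\xi\in J_j$ is resonant, unless it lies on a shoulder with reduced depth. Off these intervals, $G_{\xi\xi}\ge c|\eta^++\sigma\eta^-|-C\lambda^{-2n}$. So a pass there is resonant or has gain at least $cn$.

Fix $c_1\ll c_0/\log\lambda$. A block of kind (B1), or a short string of kind (B2), is \emph{marked} if its deepest pass is resonant, of depth $n$, and the following holds on at least one side. Within $c_1n$ steps after or before the block, and before any other pass or exchange, the orbit reaches distance $\delta$ from $\Gamma$. For a string of two passes we use the side of the deeper one.

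\begin{lem}\label{charge}
Let a block have large length $n$. Then it, an adjacent stay, the nearest pass on one side, or a stay adjacent to that pass, is a block of length at least $cn$ that is marked or has gain at least $cn$.
\end{lem}
\begin{proof}
Stays, long runs and shoulders with reduced depth have gain at least $cn$. So we may assume that the deepest pass of the block is resonant. If the orbit leaves the neighborhood of $\Gamma$ on one side before another pass or exchange, the block is marked or is adjacent to a long stay.

Otherwise the orbit follows $\Gamma$ on both sides. Then
$$\eta^+=\lambda^{-n'}(u_i+r^+),\qquad\sigma\eta^-=\lambda^{-n''}(\sigma v+r^-),$$
where $v$ is $v_{i-1}$ or $v_*$, and $r^\pm$ are small. By our choice of the constants $u_i,v_i,v_*$, the inequality \eqref{res} forces $h=h_j$, $n'=n''=n_j$ and $v=v_{i-1}$. Both $r^\pm$ are then positive, so both are at most $e^{-cn}$. Hence the pass is weak, and its two neighboring passes have depth at least $cn$.

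One of these neighbors is not weak, since the string is short. What we have just shown excludes the last alternative for that neighbor. So one of the earlier alternatives applies to it.
\end{proof}

\section{Parameter selection}\label{s:param}

Choose the fields $Z_i$ with the following property. Let $\delta'\in\{\delta,3\delta,9\delta\}$. Take two cells at distance at least $3\delta'$ from $\Gamma$, and a vector $(\pm1,\pm1)$ on each, the same vector if the cells are close together. Then some $Z_i$ equals these vectors near the cells, is bounded by an absolute constant, and is supported at distance more than $2\delta'$ from $\Gamma$.

Consider a marked block of length in $[N,2N)$, and put $p=c_0N/10$. Its \emph{window} is obtained by adding blocks on each side until the added gain reaches $p$, or until the next block is marked and has length at least $p$. In the second case we record an end marker. It gives the center visited by that block, and the label of its nearer pass if that pass has depth less than $p/5$. There are at most $p^C$ markers. A marker fixes the relevant flat coordinate at the end of the window to within $Ce^{-p}$.

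\begin{lem}\label{wegner}
Fix the itinerary and the markers of a window. Let $\mathcal K$ be the set of $t$ for which some orbit realizes them, with the central block marked. Then the dyadic cubes of side about $e^{-p}$ that meet $\mathcal K$ occupy a proportion at most $Ce^{-p/5}$ of any dyadic cube of side at least $e^{-p/10}$.
\end{lem}
\begin{proof}
Take $t,t'\in\mathcal K$ and two corresponding orbits. Their difference obeys the linear relations of Proposition \ref{blocks}. It has a forcing term $b_k=\sum_i(t_i-t_i')(Z_i+o(1))$ at the single steps outside the $\delta$-neighborhood of $\Gamma$.

Solve this system on the future side of the resonant pass, with $\delta v$ given at the near end and $\delta u$ at the far end. We obtain
$$\lambda^n\,\delta\eta^+=\sum_k\langle\zeta_k,b_k\rangle+O(e^{-p}).$$
The covectors $\zeta_k$ lie within slope $1/8$ of $\pm du$, and their signs are fixed by the itinerary. Their norms are bounded, and they decrease by a factor of at least $\lambda/C$ from one forced step to the next. If a second weak pass lies on this side, it contributes a bounded factor of fixed sign, by Lemma \ref{short}. The past side gives a similar formula for $\lambda^n\delta\eta^-$, with covectors near $\pm dv$.

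On each side, consider the first point at distance at least $\delta$ from $\Gamma$. Choose $\delta'$ so that neither of these two distances lies in $[\delta',3\delta')$. If such a distance is less than $\delta'$, the next one exceeds $3\delta'$. So on each side, the first point at distance at least $\delta'$ has distance at least $3\delta'$.

Choose $Z_i$ for these two points, with signs that make both leading terms of $\delta\eta^++\sigma\delta\eta^-$ positive. If the two points are close, the two requirements concern different components of the vector. The field $Z_i$ vanishes at all earlier points, and the later terms are negligible since $\lambda$ is large. Because the block is marked, one of the leading covectors has norm at least $c\lambda^{-c_1n}\ge e^{-p/10}$. Now \eqref{res} gives
$$|t_i-t_i'|\le Ce^{p/10}\Bigl(e^{-p}+\max_{i'\ne i}|t_{i'}-t'_{i'}|\Bigr).$$
The index $i$ depends only on the itinerary. Apply Fubini's theorem in the direction $i$.
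\end{proof}

A \emph{code} is a collection of words in the labels, with positive weights of sum at most $1/2$. It must contain every label as a one-letter word, and only finitely many longer words.

\begin{prop}\label{count}
For each $\vartheta_*$ there is $c_*>0$ with the following property. Given a code and a large $T$, outside a set of $t$ of relative measure $e^{-cT}$ the following bound holds for all $E$ and $D$. Consider the orbit segments whose itinerary is a concatenation of code words with product of weights at least $e^{-E}$, and whose marked blocks of length at least $T$ have total length at least $D$. If their blocks have length at most $n'$, then they have at most
$$C\exp\bigl(E-c_*D+Cn'\bigr)$$
different itineraries. The bound on the exceptional set is uniform in the admissible sequence.
\end{prop}
\begin{proof}
Sort the marked blocks into bands $[2^i,2^{i+1})$. Fix a large $q=q(c_0)$ and one class of $i$ modulo $q$.

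\emph{Nested windows.} In each band of this class keep every second block, choosing the parity with the larger total length. The windows of the kept blocks of one band are disjoint. They contain no marked block of a higher band. Working downward, discard the windows that straddle an end of a higher window or of the segment. At each such end we lose at most one window in each lower band. The remaining windows are nested or disjoint. For the best class modulo $q$, their central blocks have total length at least $D/(8q)-Cn'$.

\emph{New letters.} We enlarge the code band by band, starting at length $T$. A new letter consists of a central label, the markers, and two strings of earlier letters that form a window. Its weight is $e^{p/10}$ times the product of the weights of its parts. We multiply this weight by the indicator that the dyadic cube of side about $e^{-p}$ containing $t$ meets $\mathcal K$.

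The weights of the earlier letters are constant on cubes of side $e^{-p/10}$, since $q$ is large. Suppose their sum is at most $3/4$. Then the weights of all strings of earlier letters sum to at most $4$. By Lemma \ref{wegner}, the conditional expectation of the total weight of the new letters is at most $Cp^Ce^{-p/10}$. By Markov's inequality, outside a set of $t$ of measure $e^{-cT}$, all new letters together have weight less than $1/4$. Then all strings of letters have total weight at most $4$.

\emph{Counting.} Parse a given itinerary along its nested windows. At each end of a window we may have to break a code word into labels. This costs a bounded factor, which is negligible for large $T$. All the indicators equal $1$. So the itinerary gives a string of weight at least $\exp(-E+c_*D-Cn')$. Summing over the $q$ classes proves the bound.
\end{proof}

We use only codes of the following form. A label of length $n$ and gain $\gamma$ has weight $cn^{-C}e^{-\gamma/2}$; by Proposition \ref{blocks}, we can make these weights sum to at most $1/4$. The longer words have rational weights. There are countably many such codes, even as the admissible sequence varies, because labels of bounded length depend on only finitely many of the integers $L_k$.

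For each code and each $\vartheta_*=1/i$, fix a threshold $T$ so that all exceptional sets together have measure less than $1/2$. We call the remaining parameters \emph{good}. Every admissible sequence has good parameters, and the thresholds do not depend on the sequence.

\section{Large deviations}\label{s:ldp}

Let $\lambda^u(\nu)$ denote the mean positive exponent of an invariant measure $\nu$. By Ruelle's inequality $h(\nu)\le\lambda^u(\nu)$. By \cite{LY85}, equality holds exactly for SRB measures.

\begin{lem}\label{unique}
For every admissible sequence, every $t$ and every $k\ge1$, the area $m$ is the only SRB measure of $f^k$. In particular $(f,m)$ is Bernoulli.
\end{lem}
\begin{proof}
Let $\nu$ be an ergodic SRB measure of $f^k$. We first show that its typical orbits reach distance $30\delta$ from $\Gamma$.

Suppose not. The support of $\nu$ contains an unstable arc, and all iterates of this arc stay in a finite union of small disks. By connectedness, all points of the arc travel from root to root with the same passage times. By recurrence, these times cannot follow the designated sequence $n_j,n_{j+1},\dots$ forever. So infinitely often the arc reaches a root at which none of its points is coming from a pass of a long run. At such a root it is a Lipschitz graph over the horizontal, by Proposition \ref{blocks} and Lemma \ref{short}. Its length is then bounded, which contradicts expansion.

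At distance $30\delta$ from $\Gamma$, all nearby points are at single steps. So the unstable manifold is nearly horizontal there, and by expansion it eventually contains an arc of length $\delta$. The image of such an arc is $\lambda$ times longer, and a definite fraction of it is a single arc at distance at least $\delta$ from $\Gamma$. Repeating this, we get nearly horizontal arcs of a length that does not depend on $\lambda$.

For large $\lambda$, the image of such an arc crosses a fixed rectangle disjoint from $\Gamma$, because the horizontal foliation is minimal. This holds at all later times too. In the same way, stable manifolds cross this rectangle vertically. So any two ergodic SRB measures of $f^k$ are homoclinically related, and they coincide by Hopf's argument \cite{RRTU11}. Since $m$ is hyperbolic, its ergodic components are SRB measures, so $m$ is this unique measure. The Bernoulli property follows from \cite{Pes77}.
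\end{proof}

Fix a metric for the weak-$*$ topology, and let $\mathcal E_n(x)=\frac1n\sum_{i<n}\delta_{f^ix}$.

\begin{thm}\label{ldp}
For all $\vartheta_*,\epsilon>0$ there are $c,N>0$ with the following property. For every admissible sequence, every good $t$, and every $n\ge N$ with $\vartheta(n)\ge\vartheta_*$,
$$m\{x:\ \operatorname{dist}(\mathcal E_n(x),m)>\epsilon\}\le e^{-cn}.$$
\end{thm}
\begin{proof}
Suppose not. Then there are maps $f_k$ of the family and times $n_k\to\infty$ whose exceptional sets $\mathcal B_k$ have measure $e^{-o(n_k)}$. Pass to a subsequence along which $t$ converges and each $L_i$ is eventually constant. Then $f_k$ converges in $C^2$ to a member $f_*$ of the family.

\emph{Reductions.} An orbit that meets a block longer than $n'$ comes within $e^{-cn'}$ of a fixed compact piece of a separatrix. So we may discard such orbits, for some $n'=o(n_k)$, and keep measure $e^{-o(n_k)}$.

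We subdivide $\mathcal B_k$ into $e^{o(n_k)}$ parts and keep the largest. Passing to a subsequence, we find $T_k\to\infty$ for which the following limits hold uniformly on $\mathcal B_k$. Call a block \emph{long} if its length exceeds $T_k$, and \emph{short} otherwise.
\begin{itemize}
\item The part of $\mathcal E_{n_k}$ that comes from short blocks converges to a measure $\nu$ of mass at most $1$.
\item The proportion of time spent in short blocks of length more than $T$ tends to $0$ as $T\to\infty$.
\item The gain of the long blocks, divided by $n_k$, tends to a number $\Gamma_\infty$. The length of the marked long blocks, divided by $n_k$, tends to a number $D_\infty$.
\end{itemize}
There are $o(n_k)$ long blocks, so $\nu$ is $f_*$-invariant. We extend $h$ and $\lambda^u$ linearly to measures of any mass.

\emph{Area of an itinerary.} Take two points with the same itinerary on one horizontal line. Their difference stays in the unstable cone. Along strings of short blocks it expands at the rate of the unstable direction, up to $o(n_k)$ in total. Each long block expands it by at least $e^\gamma$. So the points with a given itinerary have measure at most
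$$\exp\bigl(-n_k(\lambda^u(\nu)+\Gamma_\infty-o(1))\bigr).$$

\emph{Number of itineraries.} Fix $\epsilon'>0$. Choose $T$ so large that short blocks longer than $T$ take a negligible proportion of time. Choose a finite partition with $\nu$-null boundaries and diameter less than $\epsilon(T)$. Then choose $l$ so large that the entropy of its $l$-th refinement is at most $l(h(\nu)+\epsilon')$. We also require that short blocks straddling multiples of $l$ take a negligible proportion of time, for a suitable choice of origin.

Consider the blocks inside one interval of length $l$. Given the atom of the refinement, the positions of the blocks, and the labels of those longer than $T$, a single word of labels is valid for all orbits. The positions are determined by the atom, up to a cost $\epsilon'l$. Indeed, we may use the cutting of one representative orbit between its blocks longer than $T$. Give this word a rational weight comparable to the $\nu$-measure of the atom, times the weights of the labels longer than $T$, times $e^{-C\epsilon'l}$. Code all other blocks by their own labels.

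For this code, every orbit in $\mathcal B_k$ has $E\le n_k(h(\nu)+\Gamma_\infty/2+C\epsilon')$. The threshold of the code is eventually smaller than $T_k$. By Proposition \ref{count}, the number of itineraries is at most
$$\exp\bigl(n_k(h(\nu)+\Gamma_\infty/2-c_*D_\infty+C\epsilon')\bigr).$$

\emph{Conclusion.} Multiplying the two bounds and letting $\epsilon'\to0$, we get
$$0\le h(\nu)-\lambda^u(\nu)-\Gamma_\infty/2-c_*D_\infty .$$
By Ruelle's inequality, $\Gamma_\infty=D_\infty=0$ and $h(\nu)=\lambda^u(\nu)$. By Lemma \ref{charge}, long blocks then take a vanishing proportion of time. So $\nu$ is a probability measure and is the limit of $\mathcal E_{n_k}$. By Lemma \ref{unique}, $\nu=m$. This contradicts the definition of $\mathcal B_k$.
\end{proof}

\section{Young towers and decay of correlations}\label{s:tower}

\begin{thm}\label{sphere}
Let $a_n/n\to0$. There is an area preserving $C^\infty$ diffeomorphism $f$ of $S^2$ such that:
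\begin{enumerate}
\item all invariant measures are hyperbolic, and $m$ is Bernoulli and is the unique equilibrium measure for $-\log J^uf$;
\item $m$ lifts to a Young tower for a power of $f$, whose inducing time has tail $O(e^{-a_n})$;
\item the estimate \eqref{rate} holds.
\end{enumerate}
\end{thm}

We use the following consequence of the results of Climenhaga, Luzzatto and Pesin on nice domains and first return towers. For a smooth hyperbolic ergodic measure $m$ of a $C^2$ surface diffeomorphism, let $K(x)$ be the optimal Pesin constant of $x$. It is taken with a rate below the exponents of $m$ and a sufficiently small tempering constant.

\begin{prop}[\cite{CLP22}]\label{clp}
Suppose $m\{K\le K_0\}>0$, and let $K_1\ge K_0$. Then there are an open set $O$ with $m(O\cap\{K\le K_0\})>0$, an integer $T$, and a Young tower for $f^T$ with the following properties. Its base contains almost every point of $O\cap\{K\le K_1\}$, and its inducing time is the first return time of $f^T$ to the base.
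\end{prop}

\begin{proof}[Proof of Theorem \ref{sphere}]
Choose an increasing concave sequence $b_n\ge\sqrt n$ with $b_n/n\to0$ and $b_n/\max(a_n,1)\to\infty$.

\emph{Choice of the map.} Apply Theorem \ref{ldp} with $\vartheta_*=\vartheta_0/2i$ and $\epsilon=1/i$. This gives constants $c^{(i)}$ and $N^{(i)}$. Enlarge the $N^{(i)}$ so that they increase and $c^{(i)}n\ge b_n$ for $n\ge N^{(i)}$. Choose an admissible sequence with $l_k/L_k\to0$ so slowly that $\vartheta(n)\ge\vartheta_0/2i$ for $n<N^{(i+1)}$. Choose a good $t$.

By \eqref{smooth}, $f$ is $C^\infty$. Statement (1) follows from Proposition \ref{blocks} and Lemma \ref{unique}. For every $\epsilon>0$ and all large $n$,
\begin{equation}\label{dev}
m\{\operatorname{dist}(\mathcal E_n,m)>\epsilon\}\le e^{-b_n}.
\end{equation}
This controls the Birkhoff averages of every bounded function that is continuous almost everywhere. It also controls averages along multiples of $T$, because $m$ is ergodic for $f^T$. By Proposition \ref{blocks}, the directions $E^u$ and $E^s$ are continuous almost everywhere.

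\emph{The tail.} Take $O$ and $T$ from Proposition \ref{clp}, with $K_1=2K_0$. Let $K_N$ be defined like $K$, using only times in $[-N,N]$. Put $O_N=O\cap\{K_N<K'\}$, where $K'\in(K_0,K_1)$ avoids the countably many values taken with positive probability. Shrink $O$ slightly so that its boundary is null. Then the indicator of $O_N$ is continuous almost everywhere, and $m(O_N)\ge m_0>0$ for all $N$.

Let $\eta$ be much smaller than the tempering constant. Let $\psi$ be the indicator of the set where the $l$-step expansion rate along $E^u$ or $E^s$ differs from its exponent by more than $\eta$. Choose $l$ so that $\int\psi\,dm\ll\eta m_0/T$, and then take $N\gg l$. If $x\in O_N$ and $K(x)>K_1$, then $\psi$ has average at least $\eta$ over some interval of times $[-n',n']$.

Fix $n$. By \eqref{dev}, outside a set of measure $Ce^{-cb_n}$ the following three statements hold:
\begin{itemize}
\item at least $m_0n/2$ of the points $f^{Ti}x$, $i\le n$, lie in $O_N$;
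\item the average of $\psi$ over $[-Tn,2Tn]$ is at most $2\int\psi\,dm+\epsilon$, for an $\epsilon$ as small as we like;
\item none of these points has a bad interval with $n'>Tn$.
\end{itemize}
By the Vitali covering lemma, the bad intervals with $n'\le Tn$ spoil fewer than $m_0n/4$ of these points. So the orbit returns to the base at least $m_0n/4$ times. In particular the tail of the inducing time is at most $Ce^{-cb_n}$. This proves (2).

\emph{Correlations.} We use the renewal argument of \cite{Sar02,Gou04} on the quotient tower. Let $R_n$ be the transfer operator of the first returns at time $n$, and put $R(z)=\sum R_nz^n$. Then $\|R_n\|\le Ce^{-cb_n}$. Let $\Pi$ be the eigenprojection of $R(1)$ for the eigenvalue $1$.

The weight $e^{cb_n/2}$ is submultiplicative and subexponential. So the corresponding algebra of power series has the closed unit disk as its spectrum. The series
$$B(z)=(I-R(z))(I-\Pi)+\frac{R(1)-R(z)}{1-z}\,\Pi$$
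has coefficients in this weighted $\ell^1$ space. It is invertible at every point of the closed disk, because $f^T$ is mixing. By the operator Wiener lemma, $B(z)^{-1}$ lies in the same space. Since
$$(I-R(z))^{-1}=\Bigl(I-\Pi+\frac{\Pi}{1-z}\Bigr)B(z)^{-1},$$
the renewal operators converge at the rate $e^{-cb_n/2}$. Hence correlations on the quotient tower decay like $e^{-c'b_n}$.

We pass to H\"older functions on $S^2$ by the approximation in \cite[Section 4]{You98}. Its error is exponentially small in the number of returns, which we have just bounded from below. This gives $|\Cor_n|\le C_\alpha\|\varphi\|_{C^\alpha}\|\psi\|_{C^\alpha}e^{-c_\alpha b_n}$, and hence \eqref{rate}.
\end{proof}

\section{Applications I: Arbitrary surfaces}\label{s:other}

\begin{thm}\label{all}
Let $M$ be a compact connected surface, orientable or not, possibly with boundary. Let $m$ be a smooth positive probability density on $M$, and let $a_n/n\to0$. Then some $C^\infty$ diffeomorphism of $M$ preserves $m$, is Bernoulli, has nonzero Lyapunov exponents, and satisfies \eqref{rate}.
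\end{thm}
\begin{proof}
Include in $\Gamma$ sufficiently many extra fixed points of $g$. Near each of them, $f=D_\lambda$. Following \cite{KL96}, blow these points up, using the coordinates $(\phi,I=r^2/2)$. In these coordinates $D_\lambda$ is the cotangent lift of a circle diffeomorphism that commutes with $\phi\mapsto-\phi$ and with $\phi\mapsto\phi+\pi$. It extends smoothly to $I\le0$ and preserves $dI\,d\phi$.

We may leave a new circle as a boundary component. We may glue two circles by $(\phi,I)\mapsto(-\phi,-I)$, which adds a handle. We may glue a circle to itself by $(\phi,I)\mapsto(\phi+\pi,-I)$, which adds a cross-cap. Every compact connected surface arises in this way. The new map is smooth and measurably isomorphic to $f$, and it has the same exponents. Moser's theorem adjusts the density.

Cut off a H\"older function on the new surface within distance $\epsilon$ of the blown-up points. This changes it by $O(\epsilon^2)$ in $L^1$ and gives a function on $S^2$ with H\"older norm $O(\epsilon^{-C})$. Apply Theorem \ref{sphere} with a sequence $a_n'=o(n)$ such that $a_n'/\max(a_n,1)\to\infty$, and take $\epsilon=e^{-ca_n'}$.
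\end{proof}

\section{Applications II: Mixing by incompressible flows}\label{s:flow}

\begin{thm}\label{flow}
Let $a_n/n\to0$. On $\mathbb T^2$, and on $S^2$, there is a $C^\infty$ divergence free vector field of period one in time whose period map satisfies \eqref{rate}.
\end{thm}
\begin{proof}
By Moser's theorem, an area preserving diffeomorphism that is isotopic to the identity is isotopic to it through area preserving maps. After reparametrizing time, it is the period map of such a vector field. This settles the sphere.

For the torus, the quarter turn of $\mathbb T^2$ induces an orientation preserving involution $j$ of $S^2$ with $jgj=g^{-1}$. Choose the extra fixed points to be $p$ and $jp\ne p$. Blowing them up gives an annulus. On it $g$ has fixed points on both boundary circles, so it has an integer twist number. Conjugation by $j$ preserves this number, while inversion changes its sign. So the twist number is zero.

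The map $f$ differs from $g$ by maps supported in disks that avoid $p$ and $jp$, and by a small perturbation. So it has twist number zero as well. Gluing the two circles as in Theorem \ref{all} gives a diffeomorphism of the torus that is isotopic to the identity.
\end{proof}

\end{document}
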